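# Uniqueness of blow-ups and free boundary regularity for the $N$-membrane problem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $N$-membrane problem for arbitrary $N$ in arbitrary dimension $d$. All free boundaries are $C^{1,\log}$ hypersurfaces near any intersection point at which the full contact set has positive upper density. Blow-ups are unique, with a logarithmic rate, outside a set of dimension at most $d-3$. For $N\le4$ we classify all blow-ups in every dimension, and the exceptional set is empty. The free boundaries are rectifiable and have locally finite $\mathcal H^{d-1}$ measure.

## 1. Introduction

Fix $d,N\ge2$, weights $\omega_i>0$ and constants $f_1>\dots>f_N$. Let $u$ be a local minimizer, in an open subset of $\mathbb R^d$, of
$$\int\sum_{i=1}^N\omega_i\Big(\tfrac12|\nabla u_i|^2+f_iu_i\Big)\qquad\text{subject to }u_1\ge\dots\ge u_N .$$
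Put $n=N-1$. For $1\le k\le n$ let
$$v_k=u_k-u_{k+1},\quad \Omega_k=\{v_k>0\},\quad \Lambda_k=\{v_k=0\},\quad \Gamma_k=\partial\Omega_k .$$

Near a given point, membranes that do not touch there decouple. Membranes that coincide near it merge into one heavier membrane. After this *reduction* the point lies on $\Gamma=\bigcap_k\Gamma_k$. Statements about general free boundary points refer to the reduced systems.

A *blow-up* at $x_0\in\Gamma$ is a subsequential limit of $r^{-2}v(x_0+rx)$ as $r\to0$. Every blow-up is a *cone*: a $2$-homogeneous solution $p=(p_1,\dots,p_n)$ with no component identically zero.

A *block* of $p$ is a maximal interval of indices $k$ for which $\{p_k=0\}$ has positive measure. The cone is *connected* if $\{1,\dots,n\}$ is a block. It is *standard* if each block $I$ is one-dimensional:
$$p_k=\gamma_k(\sigma_k\,x\cdot e_I)_+^2\qquad(k\in I),$$
with $\gamma_k>0$, $\sigma_k=\pm1$ and $|e_I|=1$.

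### Previous results

The case $N=2$ is the obstacle problem [C1]. For general $N$, existence is due to Chipot and Vergara-Caffarelli [CV]. Lindgren and Razani [LR] showed that the free boundaries are porous, hence Lebesgue null. The finer theory is due to Savin and Yu; see [Ma] for a recent account.

* In [SY1] they proved that $u\in C^{1,1}$, that blow-ups are cones, and that planar cones are standard. They described a classification in higher dimensions as out of reach.
* In [SY2], for $N=3$, they proved optimal $C^{1,\log}$ regularity near points with a stable half-space blow-up, and they treated two types of singular points. They left open the hybrid points, whether their four types of cones are the only ones, and the case $N\ge4$.
* In [SY3], for $d=2$ and all $N$, they proved uniqueness of blow-ups and $C^{1,\log}$ regularity near regular points.

### New results

**Theorem 1 (uniqueness).** Let $\Sigma$ be the set of free boundary points that have no standard blow-up. Then $\dim_{\mathcal H}\Sigma\le d-3$, and $\Sigma=\emptyset$ if $N\le4$ or $d=2$. At every free boundary point $x_0\notin\Sigma$ the blow-up $p$ is unique, and
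$$v(x_0+x)=p(x)+O\big(|x|^2\,|\log|x||^{-\beta}\big).$$
Here $\beta=1$ if $p$ is connected or $d\le5$, and $\beta=2/(d-3)$ otherwise.

**Theorem 2 (regular points).** Suppose that $\{u_1=u_N\}$ has positive upper density at $x_0\in\Gamma$. Then the blow-up at $x_0$ is $p_k=\frac12(f_k-f_{k+1})(x\cdot\nu)_+^2$ for a unit vector $\nu$. Near $x_0$, each $\Gamma_k$ is a $C^1$ graph in the direction $\nu$, and its normal has modulus of continuity $C/|\log r|$.

This modulus is optimal already for $N=3$ [SY2].

**Theorem 3 (cones).** A connected cone depends on at most $\max\{1,N-2\}$ variables. If $N\le4$, every cone is standard, in every dimension.

For $N=3$ the standard cones are the four types of [SY2]. Thus that list is complete, and Theorem 1 gives uniqueness at every point, including hybrid points.

**Theorem 4 (size).** Each $\Gamma_k$ has locally finite $\mathcal H^{d-1}$ measure, and $\Gamma_k\setminus\Sigma$ is covered by countably many Lipschitz graphs.

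We do not decide whether nonstandard cones exist when $N\ge5$ and $d\ge3$.

### Method

We prove a Łojasiewicz inequality on the sphere and use it as in [S, CSV]. As in [SY3], we build approximate solutions from one-dimensional ones. The main new ingredient is an explicit formula for the one-dimensional solutions. It identifies the obstruction to correcting an approximate solution as the gradient of a function $G$ of homogeneity three. A minimax argument then shows that this obstruction cannot cancel when averaged over tangential directions (Lemma 3.2). Theorem 3 rests on a quadratic form of index one. Theorem 2 also uses a new monotonicity lemma for the vector of gaps (Lemma 8.2).

## 2. Preliminaries

By [SY1] and [SY3, Lemma 2.1], $u\in C^{1,1}_{\rm loc}$. The variational inequality says that $\lambda_k=\sum_{i\le k}\omega_i(f_i-\Delta u_i)$ is nonnegative and vanishes in $\Omega_k$, and that $\lambda_N=0$. Hence
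$$\Delta v=F-A\lambda,\qquad v\ge0,\quad\lambda\ge0,\quad v\cdot\lambda=0. \tag{2.1}$$
Here $F_k=f_k-f_{k+1}>0$, and $A$ is the symmetric tridiagonal matrix with
$$A_{kk}=\omega_k^{-1}+\omega_{k+1}^{-1},\qquad A_{k,k+1}=-\omega_{k+1}^{-1}.$$
It is positive definite. Every principal submatrix $A_{JJ}$ has an entrywise nonnegative inverse, and $A^{-1}$ has positive entries.

On $\mathbb R^n$ we write $\langle a,b\rangle=a\cdot A^{-1}b$ and $|a|^2=\langle a,a\rangle$. We use four consequences of (2.1).

**(P1)** At almost every $x$, with $J=\{k:v_k(x)=0\}$, we have $\lambda_J=A_{JJ}^{-1}F_J$ and $\lambda=0$ off $J$. So $\lambda$ is bounded and $\lambda_k\ge c>0$ a.e. on $\Lambda_k$. Moreover $\lambda_k$ is a nondecreasing function of the maximal interval of $J$ containing $k$.

**(P2)** $\Delta v_k\ge F_k$ in $\Omega_k$. Hence $\sup_{B_r(x)}v_k\ge F_kr^2/2d$ for $x\in\overline{\Omega_k}$.

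**(P3)** Two solutions satisfy $\langle v-v',\Delta(v-v')\rangle\ge0$. In particular $|v-v'|^2$ is subharmonic.

**(P4)** Put $U=A^{-1}v$ and $\bar F=A^{-1}F$. Then $\Delta U=\bar F-\lambda$, so $\partial_eU_k$ is harmonic in $\Omega_k$.

By (P1), each block of a cone is a connected cone for the corresponding subsystem.

### Approximate cones

Let $S=S^{d-1}$, $\mathcal L=\Delta_S+2d$, and
$$\mathcal F(v)=\int_S\tfrac12|\nabla v|^2-d|v|^2+\langle F,v\rangle .$$
Norms $\|\cdot\|$ are taken on $S$. An *approximate cone with error $g$* is a function $v\in C^{1,1}(S;\mathbb R^n)$ satisfying
$$\mathcal Lv=F-A\lambda-g,\qquad v\ge0,\quad\lambda\ge0,\quad v\cdot\lambda=0$$
for some bounded $\lambda$. We always assume $\|v\|_{C^{1,1}}+\|\lambda\|_\infty\le M$, and constants may depend on $M$.

Let $q\ge0$ be in $H^1(S)$ and put $w=v-q$. Expanding $\mathcal F$ at $v$ and using $\lambda\cdot q\ge0$ gives
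$$\mathcal F(v)-\mathcal F(q)\le\int_S\langle g,w\rangle-\tfrac12|\nabla w|^2+d|w|^2 .$$
Interpolating $L^2$ between $H^1$ and $L^1$, we obtain
$$\mathcal F(v)-\mathcal F(q)+\tfrac18\|v-q\|_{H^1}^2\le C\big(\|g\|_{H^{-1}}^2+\|v-q\|_1^2\big). \tag{2.2}$$

Now let $v$ solve (2.1) near $\overline{B_1}$. Put $V(t)=e^{2t}v(e^{-t}\,\cdot)|_S$ and
$$W(t)=\mathcal F(V(t))-\tfrac12\|V_t(t)\|_2^2 .$$
For a.e. $t$, the function $V(t)$ is an approximate cone with error $g=V_{tt}-(d+2)V_t$. Since $\lambda\cdot V_t=0$, we get the Weiss-type identity
$$W'=-(d+2)\|V_t\|_2^2. \tag{2.3}$$

By (P3), each difference quotient $w$ of $V$ in $t$ satisfies $\langle w,w_{tt}-(d+2)w_t+\mathcal Lw\rangle\ge0$. Caccioppoli's inequality then gives $\int_{t+1}^{t+2}\|V_{tt}\|_2^2\le C\int_t^{t+3}\|V_t\|_2^2$. So for each $t\ge0$ there is $\tau\in[t+1,t+2]$ at which $V(\tau)$ is an approximate cone and
$$\|g(\tau)\|_2^2+\|V_t(\tau)\|_2^2\le C\big(W(t)-W(t+3)\big). \tag{2.4}$$

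## 3. One-dimensional solutions

Fix a connected standard cone $p$, with direction $e$ and signs $\sigma_k$. Let
$$K=\{z\in\mathbb R^n:\sigma_kz_k\ge0\text{ for all }k\}.$$
Let $\Pi$ be the nearest point projection onto $K$ for $\langle\cdot,\cdot\rangle$. It is characterized by
$$\Pi(z)=z+Am(z),\qquad \Pi(z),\,m(z)\in K,\qquad \Pi_k(z)m_k(z)=0\ \text{ for all }k. \tag{3.1}$$
The maps $\Pi$ and $m$ are continuous and piecewise linear. On the closed polyhedral cone where $\Pi_J=0$ and $m_{J^c}=0$, they are given by
$$m_J=-A_{JJ}^{-1}z_J,\qquad \Pi_{J^c}=z_{J^c}-A_{J^cJ}A_{JJ}^{-1}z_J. \tag{3.2}$$

Let $X_\pm$ be the coordinate subspace spanned by the indices with $\sigma_k=\pm1$. Let $P_\pm$ be the $\langle\cdot,\cdot\rangle$-orthogonal projection onto $X_\pm$.

**Lemma 3.1.** There is a positively $2$-homogeneous $C^{1,1}$ map $\Phi:\mathbb R^n\to[0,\infty)^n$ such that $s\mapsto\Phi(sF+z)$ solves (2.1) on $\mathbb R$ for every $z$, and $p(x)=\Phi((x\cdot e)F)$. For $\pm s\ge C|z|$,
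$$\Phi(sF+z)=\tfrac12s^2P_\pm F+sP_\pm z+c_\pm(z), \tag{3.3}$$
where $c_\pm:\mathbb R^n\to X_\pm$ is $C^{1,1}$ and positively $2$-homogeneous. Moreover
$$c(z):=c_+(z)-c_-(z)=\int_{\mathbb R}(\Pi-P_{\operatorname{sgn}s})(sF+z)\,ds. \tag{3.4}$$

*Proof.* By (3.2), the function $s\mapsto(\Pi_k-m_k)(sF+z)$ increases with slope bounded below by a positive constant. So it has a unique zero $a_k(z)$, which is Lipschitz and positively $1$-homogeneous in $z$. By (3.1), $m_k=0$ where $\sigma_k(s-a_k)\ge0$, and $\Pi_k=0$ where $\sigma_k(s-a_k)\le0$. Define
$$\Phi_k(sF+z)=\int_{a_k(z)}^s\Pi_k(tF+z)\,dt .$$
This is consistent because $a_k(z+sF)=a_k(z)-s$.

The function $\Phi_k$ is nonnegative, and it vanishes exactly where $\sigma_k(s-a_k)\le0$. Also $\partial_s^2\Phi=F-A\lambda$ with $\lambda=-\partial_sm\ge0$. This proves (2.1). For $z=0$ we obtain a cone with the contact sets of $p$, which equals $p$ by (P1).

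The derivative $D\Pi(tF+z)$ exists for $t\ne a_1(z),\dots,a_n(z)$ and depends only on the signs of the numbers $t-a_j(z)$. Therefore $D\Phi_k(z)=\int_{a_k(z)}^0D\Pi_k(tF+z)\,dt$, and this is Lipschitz because the $a_j$ are.

Finally, $\Pi(sF+z)=P_\pm(sF+z)$ for $\pm s\ge C|z|$. Integration gives (3.3) and (3.4). ∎

Call a maximal interval of indices on which $\sigma$ is constant a *run*. Let $A_0$ be obtained from $A$ by setting to zero the entries that join different runs. Define
$$\varphi(\zeta)=\max_{m\in K}\,(-2m\cdot\zeta-m\cdot Am),\qquad \Psi(\zeta)=\varphi(\zeta)+\varphi(-\zeta)-\zeta\cdot A_0^{-1}\zeta .$$
The maximizer is $m(\zeta)$, so the Euclidean gradient of $\varphi$ is $-2m$. By (3.2), $\Psi$ vanishes in conical neighborhoods of $\pm F$. Hence
$$G(z)=\int_{\mathbb R}\Psi(sF+z)\,ds$$
is $C^1$ and positively $3$-homogeneous. We have
$$\Pi(\zeta)-\Pi(-\zeta)-P_+\zeta-P_-\zeta=A\big(m(\zeta)-m(-\zeta)+A_0^{-1}\zeta\big)=-\tfrac12A\nabla\Psi(\zeta).$$
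Thus (3.4) gives
$$c(z)-c(-z)=-\tfrac12A\nabla G(z). \tag{3.5}$$

**Lemma 3.2.** Let $\mu$ be a finite positive measure on $\mathbb R^n$ with compact support. If $\int\nabla G(z)\otimes z\,d\mu=0$, then $\mu$ is supported on $\mathbb RF$.

*Proof.* The vector $\ell=A_0^{-1}F$ has positive entries. Introduce linear coordinates $b=b(z)$ by $(A_0^{-1}z)_k=\ell_kb_k$. Let
$$E=\{z:b\text{ is constant on each run}\},\qquad E'=\{z:b_k=b_{k+1}\text{ whenever }\sigma_k\ne\sigma_{k+1}\}.$$
Then $E+E'=\mathbb R^n$ and $E\cap E'=\mathbb RF$. The space $E$ is spanned by the vectors $F\mathbf 1_I$, where $I$ ranges over the runs.

*Step 1: $G$ is concave on every translate of $E$.* Define $\varphi_0$ and $G_0$ like $\varphi$ and $G$, with $A_0$ in place of $A$. Both split into sums over the runs. In each summand of $G_0$ we may translate $s$ separately, so $G_0$ is invariant under $E$.

For $m\in K$ we have $m\cdot Am\ge m\cdot A_0m$. Thus $\varphi\le\varphi_0$, and equality holds near $\pm F$ by (3.2). Therefore
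$$G(z)=G_0(z)-R(z)-R(-z),\qquad R(z)=\int_{\mathbb R}(\varphi_0-\varphi)(sF+z)\,ds\ge0 .$$

Consider the function $(t_I)\mapsto R(z+\sum_It_IF\mathbf 1_I)$. By (3.2), every component of $\nabla\varphi$ is nondecreasing in every variable. Since $\varphi_0$ splits over the runs, the mixed second differences of this function are nonpositive. The function is also unchanged when one constant is added to all the $t_I$.

After mollification, its Hessian therefore has nonpositive off-diagonal entries and zero row sums. Such a symmetric matrix is positive semidefinite. So $R$ is convex along $E$, and $G$ is concave along $E$.

*Step 2: $G>0$ on $E'\setminus\mathbb RF$.* Write $\zeta=sF+z=A_0\xi$, so that $\xi_k=\ell_k(s+b_k)$. Split $\xi=\xi'+\xi''$, where $\xi'_k=\xi_k\mathbf 1_{\{\sigma_k\xi_k>0\}}$. Then $\xi'$ and $-\xi''$ lie in $K$.

If $z\in E'$ and $\sigma_k\ne\sigma_{k+1}$, then $\xi'_k\xi'_{k+1}=\xi''_k\xi''_{k+1}=0$. So the quadratic forms of $A$ and $A_0$ agree on $\xi'$ and on $\xi''$. Testing $\varphi(-\zeta)$ with $\xi'$ and $\varphi(\zeta)$ with $-\xi''$ gives
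$$\Psi(\zeta)\ge2\xi'\cdot A_0\xi''=2\sum_{\sigma_k=\sigma_{k+1}}|A_{k,k+1}|\,(\xi_k\xi_{k+1})_- .$$
Integrating in $s$,
$$G(z)\ge\frac13\sum_k|A_{k,k+1}|\,\ell_k\ell_{k+1}\,|b_k-b_{k+1}|^3 .$$

*Step 3: $G<0$ on $E\setminus\mathbb RF$.* For $z\in E$ we have $G_0(z)=G_0(0)=0$. On each run, $\zeta$ is a multiple of $F$. So the unique maximizers defining $\varphi_0(-\zeta)$ and $\varphi_0(\zeta)$ are $\xi'$ and $-\xi''$.

If $z\notin\mathbb RF$, there is $k$ with $\sigma_k\ne\sigma_{k+1}$ and $b_k\ne b_{k+1}$. For an interval of values of $s$ we then have $\xi_k\xi_{k+1}<0$. There, one of $\xi',\xi''$ has nonzero entries at both $k$ and $k+1$. Hence $\varphi<\varphi_0$ at $\zeta$ or at $-\zeta$, and $R(z)+R(-z)>0$.

*Step 4.* Choose a linear map $\pi:\mathbb R^n\to E$ such that $z-\pi z\in E'$ for all $z$. Step 1 and Euler's identity give
$$G(z-\pi z)\le G(z)-\nabla G(z)\cdot\pi z=\nabla G(z)\cdot\big(\tfrac13z-\pi z\big).$$
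The right side has $\mu$-integral zero. Since $G=0$ on $\mathbb RF$, Step 2 shows that $z-\pi z\in\mathbb RF$ for $\mu$-a.e. $z$. So $\mu$ is supported on $E$. Finally, $3\int G\,d\mu=\int\nabla G\cdot z\,d\mu=0$, and Step 3 completes the proof. ∎

## 4. A Łojasiewicz inequality

We keep the cone $p$ of Section 3. A *model* is a function
$$q(x)=\Phi(sF+Ty),\qquad x=se+y,\quad y\perp e,$$
where $e$ is any unit vector and $T:e^\perp\to F^\perp$ is linear with $|T|\le1$. By Lemma 3.1, $q$ is an approximate cone. Its error is $g_q=-\Delta_yq$, and $|g_q|\le C|T|^2$. We denote its multiplier by $\lambda_q$.

Along the path $q_t=\Phi(sF+tTy)$ we have $|\partial_tq_t|\le C|T|$. Also $\lambda_{q_t}\cdot\partial_tq_t=0$, because $D\Phi_k=0$ where $\Phi_k=0$. Thus $\frac d{dt}\mathcal F(q_t)=\int_S\langle g_{q_t},\partial_tq_t\rangle$, and
$$|\mathcal F(q)-\mathcal F(p)|\le C|T|^3. \tag{4.1}$$

Define $\delta(v)=\min\big(\|v-q\|_1+|T|^2\big)$, the minimum being over all models.

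**Proposition 4.1.** There are $\delta_0,C>0$ such that every approximate cone with $\delta(v)\le\delta_0$ satisfies $\delta(v)\le C\|g\|_1$.

*Proof.* Otherwise there are approximate cones $v^j$ with $0<\delta_j=\delta(v^j)\to0$ and $\|g^j\|_1=o(\delta_j)$. After rotations, the minimizing models are $q^j=\Phi(sF+T_jy)$ in fixed coordinates $(s,y)$. Put
$$w^j=\frac{v^j-q^j}{\delta_j},\qquad \hat T_j=\frac{T_j}{\sqrt{\delta_j}},\qquad r^j=\frac{g^j-g_{q^j}}{\delta_j}.$$
Then $\|w^j\|_1+|\hat T_j|^2=1$, and we may assume $\hat T_j\to\hat T$. The function $|r^j|$ is bounded by a constant plus a function tending to zero in $L^1$.

*Compactness.* Let $\rho=(\kappa^2+|w^j|^2)^{1/2}$. Subtracting the two equations and using complementarity gives
$$\Delta_S\rho\ge\frac{\kappa^2|\nabla w^j|^2}{\rho^3}+\frac{\lambda_{q^j}\cdot w^j}{\delta_j\rho}-2d|w^j|-|r^j|. \tag{4.2}$$
Each product $(\lambda_{q^j})_kw^j_k$ is nonnegative.

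Letting $\kappa\to0$ gives $-\Delta_S|w^j|\le2d|w^j|+|r^j|$. The operator $(1-\Delta_S)^{-1}$ is positive and maps $L^1$ to $L^a$ for some $a>1$. So $w^j$ is bounded in $L^a$.

Integrating (4.2) with $\kappa=1$ gives
$$\int_S\frac{|\nabla w^j|^2}{\rho^3}\le C,\qquad\int_S\frac{\lambda_{q^j}\cdot w^j}{\rho}\le C\delta_j. \tag{4.3}$$
Hence $\chi(w^j)w^j$ is bounded in $H^1$ for every $\chi\in C_c^\infty(\mathbb R^n)$. Together with the $L^a$ bound, this yields a subsequence with $w^j\to w$ in $L^1$ and a.e.

The limit satisfies $-\Delta_S|w|\le2d|w|+C$, so it is bounded. Taking $\chi=1$ on a ball containing its range shows that $w\in H^1(S)$.

*The limit problem.* Let $S_\pm=S\cap\{\pm s>0\}$. Fix a compact subset of $S_\pm$ and take $j$ large.

If $\sigma_k=\mp1$, then $(\lambda_{q^j})_k\ge c$ on this set. So (4.3) shows that $w$ takes values in $X_\pm$ on $S_\pm$. Since $X_+\cap X_-=\{0\}$, the trace of $w$ on the equator is zero.

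If $\sigma_k=\pm1$, then $v^j_k$ and $q^j_k$ are positive on this set, because they converge uniformly to $\Phi_k(sF)$. So both multipliers with index $k$ vanish there. Testing the equation for $w^j$ with $X_\pm$-valued functions and using (3.3), we obtain
$$\mathcal L\big(w+c_\pm(\hat Ty)\big)=0\quad\text{in }S_\pm .$$

The function $sy_i$ lies in the kernel of $\mathcal L$ and vanishes on the equator. Green's formula therefore gives
$$\int_{S^{d-2}}c_\pm(\hat Ty)\,y_i\,dy=0\qquad\text{for all }i.$$
By (3.5), $\int_{S^{d-2}}\nabla G(\hat Ty)\otimes\hat Ty\,dy=0$. Lemma 3.2 shows that $\hat T$ has range in $\mathbb RF$. Its range also lies in $F^\perp$, so $\hat T=0$.

*A better model.* Now $\mathcal Lw=0$ in $S_\pm$ with zero boundary values. By odd reflection, $w=sL_\pm y$ on $S_\pm$ for linear maps $L_\pm$ into $X_\pm$.

The map $z\mapsto(P_+z,P_-z)$ is a bijection onto $X_+\times X_-$. Also $D\Phi(sF)=sP_{\operatorname{sgn}s}$ by (3.3). Hence $w=D\Phi(sF)Ly$ for some linear $L$. Write $Ly=(\eta\cdot y)F+T'y$, with $T'$ mapping into $F^\perp$.

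Choose rotations of the form $(s',y')=(s+\delta_j\eta\cdot y,\ y-\delta_js\eta)+O(\delta_j^2)$, and consider the models
$$\tilde q^j=\Phi\big(s'F+(T_j+\delta_jT')y'\big)=\Phi\big(sF+T_jy+\delta_jLy+o(\delta_j)\big).$$
Then $(\tilde q^j-q^j)/\delta_j\to w$ uniformly. Therefore
$$\|v^j-\tilde q^j\|_1+|T_j+\delta_jT'|^2=o(\delta_j),$$
which contradicts the definition of $\delta_j$. ∎

**Proposition 4.2.** Let $p$ be any standard cone, and let $\theta=\min\{\frac12,\frac2{d-1}\}$. There are $\delta_1,C>0$ such that every approximate cone with $\|v-p\|_\infty\le\delta_1$ satisfies
$$\mathcal F(v)-\mathcal F(p)\le C\|g\|_2^{1+\theta}. \tag{4.4}$$
If $p$ is connected, then for some rotation $p'$ of $p$,
$$|\mathcal F(v)-\mathcal F(p)|\le C\|g\|_2^{3/2},\qquad\|v-p'\|_{H^1}\le C\|g\|_2^{1/2}. \tag{4.5}$$

*Proof.* Suppose first that $p$ is connected, and let $q$ attain $\delta(v)$. Combining (2.2), (4.1) and Proposition 4.1 gives
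$$\mathcal F(v)-\mathcal F(p)\le C\big(\|g\|_1^{3/2}+\|g\|_{H^{-1}}^2\big). \tag{4.6}$$
Applying (2.2) also with $v$ and $q$ exchanged gives
$$|\mathcal F(v)-\mathcal F(q)|+\|v-q\|_{H^1}^2\le C\|g\|_2^2 .$$
Since $\|q-\Phi(sF)\|_{H^1}\le C|T|$, (4.5) follows.

In general, let $Z$ be the set of indices that belong to no block, and let $k\in Z$. By (P1), the multipliers of $p$ with indices $k\pm1$ are nonnegative multiples of indicator functions of half-spaces. So (2.1) and Liouville's theorem give
$$p_k=P+a(x\cdot e)_+^2+a'(x\cdot e')_+^2, \tag{4.7}$$
where $a,a'\ge0$ and $P$ is a quadratic form with $\Delta P=F_k$.

The polynomial $Y=F_k|x|^2/2d-P$ is harmonic. On $S\cap\{v_k=0\}$ we have $P\le p_k\le\delta_1$, so $Y\ge F_k/4d$ there if $\delta_1$ is small. Testing the equation for $v$ with $Y$ gives $\int_S\lambda Y=-\int_SA^{-1}g\,Y$. Hence
$$\|\lambda_k\|_1\le C\|g\|_1\qquad(k\in Z).$$

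Put $\tilde g=g+A(\lambda\mathbf 1_Z)$. Since $\lambda$ is bounded and $H^1(S)\subset L^{2/(1-\theta)}(S)$,
$$\|\tilde g\|_1\le C\|g\|_2,\qquad\|\tilde g\|_{H^{-1}}^2\le C\|g\|_2^{1+\theta}. \tag{4.8}$$

Let $P_Z$ be the $\langle\cdot,\cdot\rangle$-orthogonal projection onto the vectors supported in $Z$. Then $\langle a,b\rangle=\sum_Ia_I\cdot A_{II}^{-1}b_I+\langle P_Za,P_Zb\rangle$, the sum being over the blocks. Therefore
$$\mathcal F(v)=\sum_I\mathcal F_I(v_I)+\mathcal F(P_Zv),$$
where $\mathcal F_I$ is the energy of the system $(A_{II},F_I)$.

Each $v_I$ is an approximate cone for that system with error $\tilde g_I$, so (4.6) applies to it. For the last term, note that $\mathcal LP_Zp=P_ZF$ and $\mathcal LP_Z(v-p)=-P_Z\tilde g$. Expansion in spherical harmonics gives
$$\mathcal F(P_Zv)-\mathcal F(P_Zp)\le C\|\tilde g\|_{H^{-1}}^2 .$$
Summing these bounds and using (4.8) proves (4.4). ∎

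## 5. Uniqueness of standard blow-ups

We prove the last assertion of Theorem 1. Suppose $0\in\Gamma$ has a standard blow-up $p$. Take $\theta=\frac12$ if $p$ is connected, and $\theta$ as in Proposition 4.2 otherwise.

The functions $V(t)$ are bounded in $C^{1,1}$, and $W(t)$ decreases to $\mathcal F(p)$. Set
$$W_j=W(3j)-\mathcal F(p),\qquad D_j=W_j-W_{j+1}.$$
After rescaling, $\|V(0)-p\|_2$ and $W_0$ are as small as we wish.

If $\|V-p\|_\infty\le\delta_1$ on $[3j,3j+3]$, then (2.4) and Proposition 4.2 give
$$W_j\le CD_j^{(1+\theta)/2}. \tag{5.1}$$
Put $\alpha=\theta/(1+\theta)$. By (2.3), (5.1) and the concavity of $t^\alpha$,
$$\int_{3j}^{3j+3}\|V_t\|_2\,dt\le CD_j^{1/2}\le C\big(W_j^\alpha-W_{j+1}^\alpha\big). \tag{5.2}$$

The first inequality in (5.2) always holds, and $D_j\le W_0$. By the Lipschitz bound, closeness in $L^2$ implies closeness in $L^\infty$. Summing (5.2), we conclude by induction that $\|V(t)-p\|_\infty\le\delta_1$ for all $t\geq 0$.

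Now (5.1) gives $W_j\le Cj^{-(1+\theta)/(1-\theta)}$. By (5.2), $V(t)$ converges in $L^2$, necessarily to $p$, and
$$\|V(t)-p\|_2\le Ct^{-\theta/(1-\theta)}=Ct^{-\beta}.$$
By (P3), the same rate holds in $L^\infty$. ∎

## 6. Classification of cones

The planar case is due to Savin and Yu [SY1]. We include a proof, based on their shortest-arc argument, to cover general weights.

**Lemma 6.1.** A connected cone in $\mathbb R^2$ is one-dimensional.

*Proof.* We work on the unit circle, with angle $t$. Call a component of $\Omega_k$ a *$k$-arc*. Integration by parts gives $\int_S\lambda e^{2it}=0$, and $\int\Delta p_k\,e^{2it}=0$ over every $k$-arc. Since $\Delta p_k>0$ on $k$-arcs, they are longer than $\pi/2$. So there are finitely many. We use the following fact.

$(*)$ Let $h\ge0$ be a nonzero unimodal step function on $(0,l)$, with $l\le\pi$ and $\int he^{2it}=0$. Then $l=\pi$ and $h$ is constant.

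Indeed, the superlevel sets of $h$ are intervals $(a,b)$ with a common interior point $t_0$. Let $Y=\sin t\,\sin(t-t_0)$. Then $\int hY'=0$, while $Y(b)-Y(a)>0$ unless $(a,b)=(0,\pi)$.

Call a $k$-arc *good* if the contact pattern of the indices below $k$ is a.e. constant on it.

Consider any arc $I$ on which the pattern of the indices $\le k$ is a.e. constant. By (P1), $\lambda_{k+1}$ is there a nondecreasing function of $j(t)=\min\{j>k:p_j(t)>0\}$, where $\min\emptyset=n+1$. An interior plateau on which $j(t)$ has a local minimum contains a good arc. So $\lambda_{k+1}$ is unimodal on $I$ unless $I$ contains a shorter good arc.

On a good $k$-arc, $\Delta p_k$ is a positive constant plus a nonnegative multiple of $\lambda_{k+1}$. Applying $(*)$ to a shortest good arc shows that all good arcs have length at least $\pi$.

All $1$-arcs are good, so $\Lambda_1$ is an arc of length at most $\pi$. Then $\lambda_1$ is unimodal on it, and $(*)$ shows that $\Lambda_1$ is a half-circle.

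Suppose that $\Lambda_1,\dots,\Lambda_k$ are half-circles with the same endpoints. Then $\lambda_{k+1}$ is unimodal on both halves. It is constant on $\Omega_k$, by $(*)$ applied to $\Delta p_k$. It is then constant on the other half, by $(*)$ applied to $\lambda_{k+1}$. By (P1), $\Lambda_{k+1}$ agrees a.e. with one of the halves. The $(k+1)$-arcs are then good, so $\Lambda_{k+1}$ equals that half.

By induction, $\Delta p$ is constant on each half, and the lemma follows. ∎

**Proof of Theorem 3.** Let $p$ be connected and $U=A^{-1}p$. For scalar functions on $S$ put
$$Q(a,b)=\int_S\nabla a\cdot\nabla b-(d-1)ab .$$
Linear functions lie in the kernel of $Q$. Constants are $Q$-orthogonal to functions of mean zero. On functions of mean zero, $Q$ is nonnegative and vanishes only on linear functions.

The function $\partial_eU_k$ is $1$-homogeneous and harmonic in $\Omega_k$. The function $\partial_{e'}p_k$ is Lipschitz and vanishes off $\Omega_k$. Hence
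$$Q(\partial_eU_k,\partial_{e'}p_k)=0\qquad\text{for all }k,\ e,\ e'. \tag{6.1}$$
It follows that, for every diagonal matrix $D$,
$$\sum_{k,j}(DA+AD)_{kj}\,Q(\partial_eU_k,\partial_eU_j)=0. \tag{6.2}$$

Let $b(e)\in\mathbb R^n$ be the mean of $\partial_eU$ over $S$. If $b(e)=0$, then (6.2) with $D=\mathrm{Id}$ shows that $\partial_eU$ is linear. Each $\partial_ep_k$ is then linear and vanishes on a set of positive measure, so it is zero. Thus $p$ depends on at most $\operatorname{rank}b\le n$ variables.

It remains to treat the case $\operatorname{rank}b=n\ge2$. Take $D=\operatorname{diag}(t,1,\dots,1)$. The matrix $DA+AD$ is positive definite for $t=1$ and has a negative eigenvalue for $t=0$. So for some $t\in(0,1)$ it is positive semidefinite and singular. By the Perron–Frobenius theorem, its kernel is spanned by a vector $h$ with positive entries.

Choose $e$ with $b(e)=h$. The means then contribute nothing to (6.2). Hence $a\cdot\partial_eU$ is linear whenever $a\cdot h=0$. That is,
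$$\partial_eU=h\psi+\text{linear},$$
for a scalar function $\psi$ of mean one.

By (6.1), $\psi$ is $Q$-orthogonal to every $\partial_{e'}p_k$. So it is $Q$-orthogonal to every $\partial_{e'}U_k$, and hence to itself. For any $e'$, the components of $\partial_{e'}U-b(e')\psi$ therefore have mean zero and the same $Q$-Gram matrix as those of $\partial_{e'}U$. By (6.2) with $D=\mathrm{Id}$, they are linear.

It follows that $\partial_{e'}p_k=0$ whenever $(Ab(e'))_k=0$. So each $p_k$ depends on one variable: $p_k=\gamma_k(x\cdot e_k)_+^2$.

Suppose $e_1,\dots,e_k$ are parallel. By (P1), $\lambda_{k-1}$ is constant on the half-space $\Omega_k$ (with $\lambda_0=0$). So is $\Delta p_k$, and hence so is $\lambda_{k+1}$. By (P1) again, $e_{k+1}=\pm e_k$. By induction, $p$ is one-dimensional. This proves the first assertion.

If $N\le4$, every block of a cone depends on at most two variables, and Lemma 6.1 applies. ∎

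## 7. The exceptional set and the size of the free boundaries

**End of the proof of Theorem 1.** Theorem 3 and Lemma 6.1 show that $\Sigma=\emptyset$ if $N\le4$ or $d=2$.

For the dimension bound, countably many reductions on balls suffice, so we may consider $\Sigma\cap\Gamma$. We use the following standard form of dimension reduction [FRS, §7].

> Let $E\subset\mathbb R^d$ and $\Theta:E\to\mathbb R$. Suppose that for each $x\in E$ and $\varepsilon>0$ there is $\rho>0$ with this property: for every $r<\rho$, the set $\{y\in E\cap\overline{B_r(x)}:|\Theta(y)-\Theta(x)|\le\rho\}$ lies within $\varepsilon r$ of some $m$-plane through $x$. Then $\dim_{\mathcal H}E\le m$.

Write $W_v(x,r)$ for the energy in (2.3) with center $x$ and radius $r$. It is nondecreasing in $r$. Put $\Theta(x)=W_v(x,0+)$.

Let $x\in\Sigma\cap\Gamma$. By Lemma 6.1, the space of translations preserving any blow-up at $x$ has dimension at most $d-3$. Suppose the hypothesis fails at $x$ with $m=d-3$. Then there are $r_j\to0$, an associated blow-up $p$, and points $x_j\in\Gamma$ such that $\Theta(x_j)\to\Theta(x)$ and $(x_j-x)/r_j\to y$, where $p$ is not invariant along $y$.

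For every $\rho>0$,
$$W_p(y,\rho)=\lim_j W_v(x_j,\rho r_j)\ge\Theta(x)=\mathcal F(p)=W_p(y,\infty).$$
So $W_p(y,\cdot)$ is constant, and $p$ is homogeneous about $y$ by (2.3). It is also homogeneous about $0$, so it is invariant along $y$. This is a contradiction. ∎

**Proof of Theorem 4.** We adapt Caffarelli's argument [C2]. Let $w_i=\partial_eu_i$. The sum $\sum_{i\le k}\omega_iw_i$ is harmonic in $\Omega_k$, and it is harmonic everywhere for $k=N$. Summation by parts gives
$$\sum_i\omega_i\int\nabla w_i\cdot\nabla\phi_i=0$$
for all compactly supported Lipschitz $\phi$ with $\phi_k=\phi_{k+1}$ on $\Lambda_k$ for every $k$.

Take $\phi_i=\eta\sum_j\omega_j\,\tau_\varepsilon(w_i-w_j)$, where $\eta\ge0$ is a cutoff and $\tau_\varepsilon$ is truncation at $\pm\varepsilon$. This is admissible because $w_k=w_{k+1}$ on $\Lambda_k$. We obtain
$$\sum_{i<j}\omega_i\omega_j\int_{\{|w_i-w_j|<\varepsilon\}}\eta\,|\nabla(w_i-w_j)|^2\le C\varepsilon .$$

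Sum over the coordinate directions and use $\Delta v_k\ge F_k$ in $\Omega_k$. Locally, this gives $|\Omega_k\cap\{|\nabla v_k|<\varepsilon\}|\le C\varepsilon$. By (P2) and the $C^{1,1}$ bound, $\Omega_k$ fills a fixed fraction of every ball $B_r(x)$ with $x\in\Gamma_k$, and $|\nabla v_k|\le Cr$ in that ball. So $\Gamma_k$ is locally covered by $Cr^{1-d}$ balls of radius $r$, which proves the measure bound.

Now let $x\in\Gamma_k\setminus\Sigma$, with unique blow-up $p$. Some line meets $\partial\{p_k>0\}$ only at the origin. This is clear if $k$ lies in a block. Otherwise it follows from (4.7), since $P$ is positive on some punctured line.

By (P2), the rescalings of $\Gamma_k$ at $x$ accumulate only on $\partial\{p_k>0\}$. So $\Gamma_k$ avoids a truncated open double cone with vertex $x$. A set with this property at each of its points lies in countably many Lipschitz graphs [Mat, Lemma 15.13]. ∎

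## 8. Regular points

**Lemma 8.1.** If $p$ is a cone and $\{p=0\}$ has positive measure, then $p=\frac12F(x\cdot\nu)_+^2$ for a unit vector $\nu$.

*Proof.* We first show that each component of $U=A^{-1}p$ is convex. Fix $h\in\mathbb R^d$ and put
$$X_k(x)=\big(2U_k(x)-U_k(x+h)-U_k(x-h)\big)/\bar F_k .$$
This function is bounded, and it is subharmonic in $\Omega_k$ by (P4). Suppose $\mu=\sup_{k,x}X_k>0$.

On $\Lambda_k$ we have $\sum_jA_{kj}\bar F_jX_j\le0$. Since $A\bar F=F$, this gives $X_k\le(1-2c)\mu$ there, where $2c=\min_kF_k/(A_{kk}\bar F_k)$. So $(X_k-(1-c)\mu)_+$ is bounded and subharmonic in $\mathbb R^d$, and it vanishes on a cone of positive measure. The mean value inequality on large balls shows that it is zero. This contradicts the definition of $\mu$, and convexity follows.

Since $A^{-1}$ has positive entries, $Z=\{p=0\}$ equals $\{U_k=0\}$ for each $k$. It is a convex cone with nonempty interior. Choose $x^*\in\partial Z$ at which the tangent cone of $Z$ is a half-space $\{x\cdot\nu\le0\}$.

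By convexity, $U(x+tx^*)=t^2U(x^*+x/t)$ decreases as $t\to\infty$ to a limit $U^*\le U$. This limit is convex and $2$-homogeneous, and it vanishes on the half-space. So it depends only on $x\cdot\nu$.

The solution $AU^*$ is nonzero by (P2). Choose $k$ such that $(AU^*)_k>0$ in $\{x\cdot\nu>0\}$. In this half-space, $U_k-U_k^*$ is nonnegative, superharmonic and $2$-homogeneous. By Hopf's lemma at the origin, it vanishes.

Hence $\nu^\perp\subset Z$. By convexity, $p$ depends only on $x\cdot\nu$, and (P1) gives the formula. ∎

The next lemma is a vector version of a classical argument for the obstacle problem [PSU, Chapter 4].

**Lemma 8.2.** Let $v$ solve (2.1) near $\overline{B_1}$, and let $p=\frac12F(x\cdot\nu)_+^2$. Suppose that
$$\int_S|v-p|+|\nabla(v-p)|\le\varepsilon,$$
where $\varepsilon>0$ and $\nabla$ is the full gradient. Then $\partial_ev_k\ge0$ in $B_{1/4}$ for all $k$ and all unit vectors $e$ with $e\cdot\nu\ge C_0\varepsilon$. The constant $C_0$ depends only on $d$, $A$ and $F$.

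*Proof.* We use (3.1) with $K=[0,\infty)^n$. Set
$$\xi=\frac{\partial_ev}{e\cdot\nu}-v,\qquad\psi=\operatorname{dist}(\xi,K).$$
Outside $K$, the $\langle\cdot,\cdot\rangle$-gradient of the convex function $\operatorname{dist}(\cdot,K)$ is $\mathsf n(z)=-Am(z)/|Am(z)|$. It has two properties.

First, $\langle F,\mathsf n\rangle=-F\cdot m/|Am|\le-c<0$.

Second, $z_k=0$ implies $\mathsf n_k(z)=0$. Indeed, in this case $(Am)_k=\Pi_k\ge0$. If $m_k>0$, then $\Pi_k=0$. If $m_k=0$, then $(Am)_k\le0$.

Now let $\eta\ge0$ be a test function supported in $\{\psi>0\}$, and put $\phi=\eta\,\mathsf n(\xi)$. Since $\xi_k=0$ on $\Lambda_k$, the second property gives $\phi_k=0$ on $\Lambda_k$. So (P4) and (2.1) yield $\int\langle\nabla\xi,\nabla\phi\rangle=\int\langle F,\phi\rangle$. By convexity of the distance function,
$$\int\nabla\psi\cdot\nabla\eta\le\int\langle\nabla\xi,\nabla\phi\rangle\le-c\int\eta .$$
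Thus $\Delta\psi\ge c$ in $\{\psi>0\}$, and $\psi$ is subharmonic.

When $v=p$, the function $\xi$ takes values in $K$ on $\overline{B_1}$. Hence $\int_S\psi\le C/C_0$, and so $\psi\le C/C_0$ in $B_{1/2}$. On the other hand, if $\psi(x)>0$ for some $x\in B_{1/4}$, the maximum principle gives $\sup_{B_{1/4}(x)}\psi\ge c/32d$. For large $C_0$ we conclude that $\psi=0$ in $B_{1/4}$. ∎

**Proof of Theorem 2.** Take $x_0=0$. By the density assumption, some blow-up vanishes on a set of positive measure. Lemma 8.1 identifies it, and it is unique by Theorem 1. We may take $\nu=e_1$.

Fix a small $\varepsilon_0>0$. After rescaling, $|D^2v|\le M$ in $B_2$, and Lemma 8.2 gives
$$\partial_ev_j\ge0\ \text{ in }B_2\qquad\text{for all }j\text{ and all unit }e\text{ with }e\cdot e_1\ge\varepsilon_0. \tag{8.1}$$
In particular, each $\Gamma_k$ is near $0$ a Lipschitz graph in the direction $e_1$.

Fix $x\in\Gamma_k\cap B_1$ and a small $r$. This point need not lie on the other free boundaries, so we first choose a suitable range of scales.

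*Choice of scales.* The numbers $\operatorname{dist}(x,\Gamma_j)$, for $j\ne k$, cut $[r,1]$ into at most $n$ intervals. One of them, $(\rho_1,\rho_2)$, satisfies $\log(\rho_2/\rho_1)\ge|\log r|/n$. Each $\Gamma_j$ either meets $\overline{B_{\rho_1}(x)}$ or misses $B_{\rho_2}(x)$.

Remove the latter indices by reduction in $B_{\rho_2}(x)$. We obtain one of finitely many systems $(\hat A,\hat F)$. Its solution $\hat v$ consists of some of the original gaps, including $v_k$, and all its free boundaries meet $\overline{B_{\rho_1}(x)}$.

For $\rho_1/\varepsilon_0\le\rho\le\rho_2/2$, the functions $\rho^{-2}\hat v(x+\rho\,\cdot)$ are uniformly bounded in $C^{1,1}(B_2)$. We claim that they are $\delta_1$-close on $S$ to $\hat p=\frac12\hat F(x_1)_+^2$ if $\varepsilon_0$ is small. Indeed, by (8.1), any limit as $\varepsilon_0\to0$ is a nondecreasing solution depending only on $x_1$. By (P2), all its free boundaries contain $0$. So it equals $\hat p$.

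*A flat scale.* Define $V$, $W_j$ and $D_j$ as in Section 5, for $\hat v$ and $\hat p$, with center $x$ and initial radius $\rho_2/2$. The range of scales above corresponds to $0\le j\le l$, where $l\ge c|\log r|$. The numbers $W_j$ are nonincreasing but may now be negative. By (2.4) and (4.5),
$$|W_j|+|W_{j+1}|\le CD_j^{3/4}\qquad(0\le j<l).$$

Iterating forward where $W_j>0$, and backward where $W_j<0$, gives
$$-C(l-j)^{-3}\le W_j\le Cj^{-3}.$$
So the sum of the $D_j$ over the middle third of the range is at most $Cl^{-3}$. Therefore some $D_j$ is at most $Cl^{-4}$.

By (2.4) and (4.5), at the corresponding time $\tau$ there is a rotation $\hat p'=\frac12\hat F(x\cdot\nu')_+^2$ of $\hat p$ such that
$$\|V(\tau)-\hat p'\|_{H^1}+\|V_t(\tau)\|_2\le C/l .$$
The corresponding radius is at least $\rho_1/\varepsilon_0\ge4r$.

*Conclusion.* By Lemma 8.2, $v_k$ is nondecreasing in $B_r(x)$ along every unit vector $e$ with $e\cdot\nu'\ge C/|\log r|$. Consequently,
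$$|(y-y')\cdot\nu'|\le\frac{C\,|y-y'|}{|\log r|}\qquad\text{for all }y,y'\in\Gamma_k\cap B_r(x).$$
So the normal of the Lipschitz graph $\Gamma_k$ has essential oscillation at most $C/|\log r|$ in $B_r(x)$. The constant does not depend on $x$ or $r$, and the theorem follows. ∎

## References

* [C1] L. Caffarelli, *The regularity of free boundaries in higher dimensions*, Acta Math. 139 (1977).
* [C2] L. Caffarelli, *A remark on the Hausdorff measure of a free boundary, and the convergence of coincidence sets*, Boll. Un. Mat. Ital. A (5) 18 (1981).
* [CV] M. Chipot, G. Vergara-Caffarelli, *The N-membranes problem*, Appl. Math. Optim. 13 (1985).
* [CSV] M. Colombo, L. Spolaor, B. Velichkov, *On the asymptotic behavior of the solutions to parabolic variational inequalities*, arXiv:1809.06075.
* [FRS] A. Figalli, X. Ros-Oton, J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020).
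* [LR] E. Lindgren, A. Razani, *The N-membranes problem*, Bull. Iranian Math. Soc. 35 (2009).
* [Ma] K. Ma, *The Alt–Phillips multiple membrane free boundary problem*, arXiv:2611.11736.
* [Mat] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.
* [PSU] A. Petrosyan, H. Shahgholian, N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, AMS, 2012.
* [S] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).
* [SY1] O. Savin, H. Yu, *On the multiple membranes problem*, J. Funct. Anal. 277 (2019); arXiv:1801.05523.
* [SY2] O. Savin, H. Yu, *Free boundary regularity in the triple membrane problem*, Ars Inven. Anal. (2021), Paper No. 3; arXiv:2002.10628.
* [SY3] O. Savin, H. Yu, *Free boundary regularity in the multiple membrane problem in the plane*, J. Reine Angew. Math. (2023); arXiv:2109.10182.
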